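# Superlinear elliptic problems with only finitely many solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rabinowitz and Struwe asked whether a superlinear subcritical problem $-\Delta u=f(x,u)$ must have infinitely many solutions when $f$ is not odd. We show that the answer is no on every bounded $C^2$ domain in every dimension $N\ge2$. We construct a nonlinearity satisfying the Ambrosetti–Rabinowitz hypotheses for which the Dirichlet problem has exactly three nontrivial solutions. Thus the three-solutions theorem of Z.-Q. Wang is optimal. With the same nonlinearity and a suitable smooth forcing term there is no solution at all. The construction also works for Neumann and Robin conditions and for any bounded potential. When the linear part is not positive definite, it gives exactly one nontrivial solution.

## 1. Introduction

### The problem and earlier results

Consider, on a bounded domain $\Omega\subset\mathbb R^N$, the problem
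$$-\Delta u=f(x,u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1.1}$$
With $F(x,t)=\int_0^tf(x,s)\,ds$, the classical hypotheses are:

* **(H1)** $f\in C^1(\overline\Omega\times\mathbb R)$ and $|f_t(x,t)|\le C(1+|t|^{p-1})$, where $p>1$ and $(N-2)p<N+2$.
* **(H2)** $0<\mu F(x,t)\le tf(x,t)$ for some $\mu>2$ and all large $|t|$.
* **(H3)** $f(x,t)=o(t)$ as $t\to0$, uniformly in $x$.

Ambrosetti and Rabinowitz [AR] found a positive and a negative solution, and infinitely many solutions when $f$ is odd in $t$. Wang [W] found a third nontrivial solution without oddness; see [BW, CCN] for sign-changing solutions. Rabinowitz and Struwe asked whether there are always infinitely many solutions. See [R, S2], and the introduction of [LL] for the history of the question.

A positive answer has been widely expected. In dimension one, oddness is not needed [E, N]. Infinitely many solutions also persist under suitable lower-order perturbations of an odd nonlinearity [BB, S1, R, BL, T]. For example, $-\Delta u=|u|^{p-1}u+h$ has infinitely many solutions when $1<p<N/(N-2)$ [BL]. A conditional approach to larger $p$ is given in [MP2]. The recent preprint [LL] claims a positive answer under (H1)–(H3); we return to it below.

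Papageorgiou, Rădulescu and Repovš [PRR] studied the Robin problem with an indefinite potential. They obtained one nontrivial solution without symmetry (their Theorem 8) and an unbounded sequence of solutions for odd $f$ (their Theorem 24).

### The result

Throughout, $N\ge2$, $\Omega\subset\mathbb R^N$ is a bounded connected open set with $C^2$ boundary, and $\xi\in L^\infty(\Omega)$. We write $L=-\Delta+\xi$, always with one fixed boundary condition:
$$u=0\qquad\text{or}\qquad \partial_\nu u+\beta u=0,\quad 0\le\beta\in W^{1,\infty}(\partial\Omega).$$
Let $\lambda_1$ be the first eigenvalue of $L$. Solutions are weak solutions in $H^1_0(\Omega)$ or $H^1(\Omega)$, respectively.

**Theorem 1.** *There is $p_0\in(1,1+2/N]$, depending on $\Omega$ and $L$, with the following property. For every $p\in(1,p_0)$ there is a function*
$$f(x,t)=|t|^{p-1}t+k(x,t),\qquad k\in C^\infty(\overline\Omega\times\mathbb R),\quad k=0\text{ for small }|t|,$$
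*and there are constants $C>0$ and $\mu>2$, such that for $t\neq0$*
$$|t|^{p+1}\le tf(x,t)\le C|t|^{p+1},\qquad (\mu-1)\frac{f(x,t)}t\le f_t(x,t)\le C|t|^{p-1}, \tag{1.2}$$
*and the following statements hold.*

**(a)** *If $\lambda_1>0$, then $Lu=f(x,u)$ has exactly three nontrivial solutions. One is positive, one is negative, and one changes sign.*

**(b)** *If $\lambda_1\le0$, then $Lu=f(x,u)$ has exactly one nontrivial solution.*

**(c)** *For some $h\in C_c^\infty(\Omega)$, the problem $Lu=f(x,u)+h$ has no solution.*

**(d)** *For every $h\in L^\infty(\Omega)$, every solution of $Lu=f(x,u)+h$ satisfies $\|u\|_\infty\le C(1+\|h\|_\infty)$.*

Integrating the lower bound for $f_t$ in (1.2) gives $0<\mu F\le tf$ for all $t\ne0$. So $f$ satisfies (H1)–(H3), and moreover $f(x,t)/|t|$ is strictly increasing in $t$. This has three consequences.

1. The question of Rabinowitz and Struwe has a negative answer for every $N\ge2$. Hypotheses (H1)–(H3) do not even imply a fourth nontrivial solution of (1.1).
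2. The function $f$ satisfies the hypotheses $H(f)_1$ of [PRR]. Hence their Theorem 8 cannot be improved to two nontrivial solutions, and oddness cannot be removed from their Theorem 24.
3. The function $f$ satisfies all hypotheses of [LL, Theorem 1.1], so that statement is false for $N\ge2$.

We have not examined all details of [LL]. We only note that its outline derives Morse index bounds from maxima of the energy on submanifolds moved by a flow. At such a maximum, the second-order condition involves the curvature of the submanifold as well as the Hessian.

Our $f$ depends on $x$, and $p$ is close to $1$. Theorem 1 does not decide the autonomous case, nor the Bahri–Lions problem for $|u|^{p-1}u+h$.

### Idea of the proof

A *positive well* is a term $W(x)g(u)$, where $W\ge0$ is large and supported in a tiny ball and $g(u)$ behaves like $u^+$. If $W$ is large enough, a solution cannot be large and positive throughout a small ball around the well. The well is also a nonnegative source, so it can only raise the solution. Since points have zero capacity for $N\ge2$, it therefore acts as an upper constraint on the surrounding field. A negative well acts as a lower constraint.

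A net of wells of one sign gives a one-sided bound on solutions. This bound does not depend on what sources of the opposite sign do away from the net. Under its protection we switch on, at a larger amplitude, a new net of wells of the opposite sign, and no new solution appears. Alternating the signs and refining the nets makes room for a uniformly superlinear term. Only the first one or two wells create solutions.

Several ingredients are borrowed. The obstruction caused by a large one-sided coefficient is that of Ambrosetti–Prodi problems [AP]. The scaling of the wells is that of point interactions [AGHH]. The spike solutions of asymmetric problems in [DY, MP1] suggested treating the wells as point charges. Lemma 3 below is a growth lemma of Landis type, and Lemma 4 uses rescaling as in [GS].

## 2. Three linear lemmas

Write $B_s=B(0,s)$ and $\mathcal W(D)=\bigcap_{s<\infty}W^{2,s}(D)$. We use the following standard facts.

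* Local and global $W^{2,s}$ estimates hold up to the boundary [GT, G]. In particular, weak solutions of the subcritical equations considered here belong to $\mathcal W(\Omega)\subset C^1(\overline\Omega)$.
* The maximum principles and Harnack's inequality hold in their usual forms for bounded potentials [GT].
* *Unique continuation.* If $|\Delta v|\le C|v|$ in a connected open set and $v$ vanishes on a set of positive measure, then $v\equiv0$ (see [FG]).
* *Green functions.* Let $\Gamma(|x|)$ be the fundamental solution of $-\Delta$, so that $\Gamma(s)=c_Ns^{2-N}$ for $N\geq3$ and $\Gamma(s)=\frac1{2\pi}\log\frac1s$ for $N=2$. Let $-\Delta+V$, with $V$ bounded and one of the above boundary conditions, be invertible. Its inverse is compact from $L^N$ to the continuous functions. Its Green function $G$ is symmetric and continuous off the diagonal, and
$$G(x,y)/\Gamma(|x-y|)\to1\quad\text{as }|x-y|\to0, \tag{2.1}$$
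uniformly on compact subsets of the domain.

We use the same letter for a Green function and its integral operator.

The first lemma contains the main mechanism. It requires no upper bound on the source $\zeta$ and no lower bound on $v$.

**Lemma 2.** *There are $r,\theta,\eta_0\in(0,1/4)$, depending only on $N$, with the following property. Let $M>0$, and let $v\in\mathcal W(B(z,\ell))$ satisfy*
$$-\Delta v=\zeta+R,\qquad |R|\le\eta_0\ell^{-2}(|v|+M),$$
*where $\zeta\ge0$ is bounded and vanishes outside $B(z,r\ell)$. Suppose that*
$$v\le M\ \text{ on }\partial B(z,\ell),\qquad \min_{\overline B(z,r\ell)}v\le M/2 .$$
*Then $v\le(1-\theta)M$ on $\partial B(z,\ell/2)$.*

*Proof.* By scaling, take $z=0$ and $\ell=M=1$. Put $V=R\operatorname{sgn}(v)/(|v|+1)$ and $w=1-v$. Then $|V|\le\eta_0$ and
$$(-\Delta-V)w=-\zeta+R',\qquad R'=-V-\frac R{|v|+1},\qquad |R'|\le2\eta_0 .$$
The first Dirichlet eigenvalue of $B_1$ exceeds $1$. So $-\Delta-V$ satisfies the maximum principle in $B_1$, and its Dirichlet Green function $\mathcal G$ lies between those of $-\Delta+1$ and $-\Delta-1$. Write
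$$w=w_0-\mathcal G\zeta+\mathcal GR',$$
where $(-\Delta-V)w_0=0$ and $w_0=w\ge0$ on $\partial B_1$. Then $w_0\ge0$ and $|\mathcal GR'|\le C\eta_0$ with $C=C(N)$.

By Harnack's inequality there is $c=c(N)\in(0,1)$ such that $w_0(x)\ge c\,w_0(x')$ for all $x,x'\in\overline B_{1/2}$.

For $|x|=1/2$ and $|y|\le1/4$, $\mathcal G(x,y)$ is bounded by a dimensional constant. Since $N\ge2$, the infimum of $\mathcal G(x',y)$ over $|x'|,|y|\le r$ tends to infinity as $r\to0$, uniformly in $V$. Fix $r$ so small that
$$\mathcal G(x,y)\le c\,\mathcal G(x',y)\qquad\text{for }|x|=\tfrac12,\quad |x'|,|y|\le r .$$
Choose $x'\in\overline B_r$ with $w(x')\ge1/2$. Since $\zeta\ge0$, for $|x|=1/2$ we get
$$w(x)\ge c\,(w_0-\mathcal G\zeta)(x')-C\eta_0\ge \frac c2-2C\eta_0 .$$
Take $\eta_0\le c/(8C)$ and $\theta=c/4$. ∎

Fix $\ell_*\in(0,1]$ so small that the following two properties hold for $0<\ell\le\ell_*$.

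* Every point of $\overline\Omega$ is within distance $4\ell$ of $\Omega^{4\ell}=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)\ge4\ell\}$.
* If $B(z,\ell)\subset\Omega$, then
$$(x-z)\cdot\nu(x)\ge0\qquad\text{for all }x\in\partial\Omega\text{ with }|x-z|\le15\ell. \tag{2.2}$$

Both follow from the $C^2$ regularity of $\partial\Omega$. For (2.2), Taylor expansion of the signed distance at $x$ gives $\ell\le\operatorname{dist}(z,\partial\Omega)=(x-z)\cdot\nu(x)+O(\ell^2)$.

For a Lipschitz function $w\ge0$ on $\overline\Omega$ and a constant $a\ge0$, we write $w\in\mathcal S(a)$ if
$$\int_\Omega\nabla w\cdot\nabla\phi\le a\int_\Omega\phi$$
for every Lipschitz $\phi\ge0$ on $\overline\Omega$ that vanishes on $\{w=0\}$.

**Lemma 3.** *There are $c_1,\vartheta\in(0,1)$, depending only on $N$, with the following property. Let $\ell\le\ell_*$ and $B(z,\ell)\subset\Omega$. Suppose that $0\le w\le H$, that $w=0$ on $B(z,\ell/2)$, and that $w\in\mathcal S(c_1H\ell^{-2})$. Then $w\le(1-\vartheta)H$ on $\overline\Omega\cap\overline B(z,14\ell)$.*

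*Proof.* For $s=|x-z|/\ell\ge1/2$ put
$$\psi(x)=H\,\frac{2^N-s^{-N}}{2^N-15^{-N}} .$$
This function is nonnegative and radially increasing, and $\psi\ge H$ for $s\ge15$. Since $\Delta|x|^{-N}=2N|x|^{-N-2}$, we can choose $c_1$ and $\vartheta$ so that
$$-\Delta\psi\ge c_1H\ell^{-2}\ \text{ for }s\le15,\qquad \psi\le(1-\vartheta)H\ \text{ for }s\le14 .$$
Let $\phi=(w-\psi)^+$, extended by zero to $B(z,\ell/2)$. It is an admissible test function and vanishes for $s\ge15$. By (2.2), $\phi\,\partial_\nu\psi\ge0$ on $\partial\Omega$. Integration by parts gives
$$\int\nabla\psi\cdot\nabla\phi\ge c_1H\ell^{-2}\int\phi\ge\int\nabla w\cdot\nabla\phi .$$
Thus $\int|\nabla\phi|^2\le0$. Since $\Omega$ is connected, $\phi=0$. ∎

**Lemma 4.** *For every $A\ge1$ there is $C_A$, depending also on $\Omega$ and the boundary condition, with the following property. Let $0<\ell\le1$ and $S>0$. Let $v\in\mathcal W(\Omega)$ satisfy the boundary condition and*
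$$|\Delta v|\le A\ell^{-2}(|v|+S).$$
*Let $Y$ be a finite set such that every point of $\overline\Omega$ is within distance $A\ell$ of $Y$. Suppose that for every $y\in Y$,*
$$B(y,\ell)\subset\Omega,\qquad v\le S\ \text{ on }B(y,\ell),\qquad \max_{\overline B(y,\ell/2)}v\ge-S .$$
*Then $\|v\|_\infty\le C_AS$.*

*Proof.* Otherwise there are $v_i,\ell_i,S_i,Y_i$ as in the statement with $\|v_i\|_\infty=1$ and $S_i\to0$. Choose $x_i$ with $|v_i(x_i)|=1$, and $y_i\in Y_i$ with $|x_i-y_i|\le A\ell_i$. Put
$$V_i(X)=v_i(y_i+\ell_iX)\quad\text{on}\quad\Omega_i=(\Omega-y_i)/\ell_i\supset B_1 .$$
The domains $\Omega_i$ are uniformly $C^2$, the rescaled Robin coefficients are bounded in $W^{1,\infty}$, and $|\Delta V_i|\le A(|V_i|+S_i)$. So the $V_i$ satisfy uniform local $W^{2,s}$ bounds and gradient bounds up to the boundary.

Along a subsequence, $\Omega_i$ converges locally to a connected open set $\Omega_\infty\supset B_1$. This set is $\mathbb R^N$, a half-space, or a translated dilate of $\Omega$. Along a further subsequence, $V_i\to V$ locally uniformly in $\Omega_\infty$, and $|\Delta V|\le A|V|$.

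By the gradient bound, $|V_i|\ge1/2$ at some point that stays at bounded distance from $0$ and away from $\partial\Omega_i$. Hence $V\not\equiv0$.

On the other hand, $V\le0$ in $B_1$ and $V$ has a zero in $\overline B_{1/2}$. The strong maximum principle gives $V=0$ in $B_1$. Unique continuation gives $V\equiv0$, a contradiction. ∎

## 3. A single well

Fix a smooth convex function $g$ with
$$g(t)=0\ \text{ for }t\le1,\qquad g(t)=t-2\ \text{ for }t\ge3 .$$
For $T>0$ put $g_T(t)=Tg(t/T)$. We call $T$ the *threshold*, since $g_T(t)=0$ for $t\le T$. We have
$$(t-2T)^+\le g_T(t)\le t^+,\qquad 0\le g_T'\le1,\qquad g_T(t)\le t\,g_T'(t). \tag{3.1}$$

Fix $\omega\in C^\infty(\mathbb R^N)$, positive in $B_1$ and zero elsewhere. On $C(\overline B_1)$, with the supremum norm $\|\cdot\|$, define
$$K\phi(X)=\int_{B_1}|X-Y|^{2-N}\omega(Y)\phi(Y)\,dY .$$
For $N=2$ the factor $|X-Y|^{2-N}$ is the constant $1$.

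The operator $K$ is compact and strongly positive. By the Krein–Rutman theorem, its spectral radius is an algebraically simple eigenvalue with a strictly positive eigenfunction $\varphi$. Multiply $\omega$ and $\varphi$ by constants so that $K\varphi=\varphi$ and $\int\omega\varphi=1$. Put
$$\langle\phi\rangle=\int_{B_1}\omega\varphi\phi .$$
Then $\langle1\rangle=1$ and $\langle K\phi\rangle=\langle\phi\rangle$. For $\phi\ge0$,
$$\min K\phi\ge c\langle\phi\rangle,\qquad \|K\phi\|\le\tfrac18\|\phi\|+C\langle\phi\rangle . \tag{3.2}$$
The second inequality follows by splitting the integral into a small ball around $X$ and its complement.

**Lemma 5.** *There is $\kappa\in(1,2)$ such that $\mathrm{Id}-\kappa K$ is invertible and the equation $U=\kappa Kg(U)$ has exactly two solutions in $C(\overline B_1)$: the zero function, and a function $U_*$ with $\min U_*>3$.*

*Proof.* The eigenvalue $1$ is isolated and simple. So for $\kappa>1$ close to $1$, the operator $\kappa K-\mathrm{Id}$ is invertible and
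$$U_*:=2+2(\kappa K-\mathrm{Id})^{-1}1=\frac{2\varphi}{(\kappa-1)\langle\varphi\rangle}+O(1)>3 .$$
This is the unique solution of $U=\kappa K(U-2)$. Hence it is the unique solution of $U=\kappa Kg(U)$ with $U\ge3$.

Let $U\ne0$ be any solution, and put $q=\langle g(U)\rangle$. Then $U\ge0$ and $\|U\|>1$. By (3.2), $\|U\|\le\frac14\|U\|+2Cq$ and $\min U\ge cq$. Therefore $\min U\ge c'$, with $c'\in(0,1)$ independent of $\kappa$. Since $t-g(t)\ge\min\{t,1\}$,
$$(\kappa-1)q=\langle U-g(U)\rangle\ge c' .$$
Thus $\min U\ge cc'/(\kappa-1)>3$ when $\kappa$ is close to $1$. ∎

Fix this $\kappa$ and put $\kappa'=(1+\kappa)/2$. Fix $C_0\ge3$ with $(1-2/C_0)\kappa'>1$. For small $\varrho>0$ define
$$\gamma=\Gamma(\varrho),\qquad W(x)=\kappa\gamma^{-1}\varrho^{-N}\omega(x/\varrho).$$
Note that $\gamma\to\infty$ as $\varrho\to0$.

Let $G$ be a Green function as in (2.1), and let $z,z'$ be fixed interior points. Define
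$$K_{z,z'}\phi(X)=\frac\kappa\gamma\int_{B_1}G(z+\varrho X,z'+\varrho Y)\,\omega(Y)\phi(Y)\,dY .$$
This is the value at $z+\varrho X$ of the Green potential of $W(\cdot-z')\,\phi((\cdot-z')/\varrho)$.

The ratio $\Gamma(\varrho|X-Y|)/\gamma$ equals $|X-Y|^{2-N}$ if $N\ge3$, and $1+\log|X-Y|/\log\varrho$ if $N=2$. So by (2.1), as $\varrho\to0$,
$$K_{z,z}\to\kappa K\ \text{ in operator norm},\qquad K_{z,z}\phi\ge(\kappa-o(1))K\phi\ \text{ for all }\phi\ge0 . \tag{3.3}$$
Consequently, for small $\varrho$ and all $\phi\ge0$,
$$\langle K_{z,z}\phi\rangle\ge\kappa'\langle\phi\rangle,\qquad \|K_{z,z}\phi\|\le\tfrac12\|\phi\|+C\langle\phi\rangle, \tag{3.4}$$
with $C$ independent of $\varrho$.

**Lemma 6.** *Fix a ball $B$ centred at $0$ and a number $a\ge0$. If $\varrho$ is small, no positive $v\in\mathcal W(B)$ satisfies $-\Delta v+av\ge(1-2/C_0)Wv$ in $B$.*

*Proof.* Use the Dirichlet Green function of $-\Delta+a$ in $B$. By the maximum principle, $V(X)=v(\varrho X)$ satisfies $V\ge(1-2/C_0)K_{0,0}V$. Then (3.4) gives $\langle V\rangle\ge(1-2/C_0)\kappa'\langle V\rangle>\langle V\rangle$, a contradiction. ∎

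## 4. The first wells

The remaining parameters are chosen in the order $\ell_0,\ \ell_1,\ \varrho,\ \delta,\ p,\ \varepsilon$.

### Nets

For every $\ell\le\ell_*$ there are disjoint finite sets $P,Q$ such that:

* the closed balls $\overline B(z,\ell)$, $z\in P\cup Q$, are pairwise disjoint and contained in $\Omega$;
* every point of $\overline\Omega$ is within distance $14\ell$ of $P$, and also of $Q$.

Indeed, take a maximal $8\ell$-separated subset of $\Omega^{4\ell}$ and translate it by $\pm(2\ell,0,\dots,0)$. Once a scale $\ell_n$ is chosen, $P_n$ and $Q_n$ denote such sets for $\ell=\ell_n$.

Let $\lambda_+$ be the least positive eigenvalue of $L$. Put
$$(\tau,d)=(0,2)\ \text{ if }\lambda_1>0,\qquad(\tau,d)=(\lambda_+/2,\,1)\ \text{ if }\lambda_1\le0 .$$
Then $L-\tau$ is invertible. From now on, $G$ is its Green function. If $\lambda_1\le0$, then $G$ maps the positive first eigenfunction to a negative function. In that case we fix points $x^*\ne y^*$ in $\Omega$ with $G(x^*,y^*)<0$.

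Put $\eta=\min\{\eta_0,\ c_1\theta\vartheta/2\}$, and fix $\ell_0\le\ell_*$ with
$$\|\xi\|_\infty+\tau+1\le\tfrac13\eta\,\ell_0^{-2}. \tag{4.1}$$
Fix a compact connected set $E_0\subset\Omega$ that contains all the balls $\overline B(y,\ell_0/2)$, $y\in P_0$. If $\lambda_1\le0$, we require it also to contain $x^*$ and $y^*$. For $\ell_1<\ell_0$ define
$$P_1'=\{z\in P_1:\operatorname{dist}(z,E_0)\le14\ell_1\},\qquad Q_1'=\{z\in Q_1:\operatorname{dist}(z,E_0)\le14\ell_1\}.$$
Give the points of $P_1'$ the sign $+1$ and those of $Q_1'$ the sign $-1$. Call two distinct points $z,z'$, with signs $\sigma,\sigma'$, *adjacent* if $\sigma\sigma'G(z,z')>0$.

By (2.1), if $\ell_1$ is small, points of equal sign at distance at most $28\ell_1$ are adjacent. The balls $\overline B(z,14\ell_1)$, $z\in P_1'$, cover the connected set $E_0$, and each of them meets it. So $P_1'$ is connected as a graph, and likewise $Q_1'$. If $\lambda_1\le0$ and $\ell_1$ is small, a point of $P_1'$ near $x^*$ is adjacent to a point of $Q_1'$ near $y^*$. The whole graph is then connected.

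Fix such an $\ell_1$. We can list $P_1'\cup Q_1'$ as $z_1,\dots,z_m$, with signs $\sigma_1,\dots,\sigma_m$, so that $\sigma_1=+1$, $\sigma_2=-1$ if $d=2$, and
$$\text{every }z_j\text{ with }j>d\text{ is adjacent to some }z_i\text{ with }i<j. \tag{4.2}$$
Finally, fix $h_0\in C_c^\infty(\Omega)$ with $(Gh_0)(z_1)=3$.

### The problem with finitely many wells

Put $W_i=W(\cdot-z_i)$. For $j\le m$, thresholds $0<T_1\le\dots\le T_j$ and $\tilde h\in L^\infty(\Omega)$, consider
$$(L-\tau)u=\sum_{i=1}^j\sigma_iW_i\,g_{T_i}(\sigma_iu)+\tilde h . \tag{4.3}$$

**Lemma 7.** *For every sufficiently small $\varrho$ the following hold.*

**(i)** *There is $C_1$, independent of the thresholds and of $\tilde h$, such that for $d<j\le m$ every solution of (4.3) satisfies*
$$\|u\|_\infty\le C_1(T_{j-1}+\|\tilde h\|_\infty).$$

**(ii)** *If $j=d$, all thresholds equal $1$, and $\tilde h=h_0$, then (4.3) has no solution.*

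**(iii)** *If $j=d$, all thresholds equal $1$, and $\tilde h=0$, then (4.3) has exactly $2^d$ solutions $u_I$, indexed by the subsets $I\subset\{1,\dots,d\}$, with $u_\emptyset=0$. For $i\le d$, on $\overline B(z_i,\varrho)$ we have $\sigma_iu_I>3$ if $i\in I$, and $\sigma_iu_I<1$ if $i\notin I$. The operators $L_I=L-\tau-\sum_{i\in I}W_i$ are invertible.*

*Proof.* In this proof $c$ and $C$ are positive constants independent of $\varrho$, of the thresholds and of $\tilde h$. For a solution $u$ and $i\le j$ put
$$U_i(X)=\sigma_iu(z_i+\varrho X),\qquad\phi_i=g_{T_i}(U_i)\ge0,\qquad q_i=\langle\phi_i\rangle .$$
Write $K_{il}=K_{z_i,z_l}$. Applying $G$ to (4.3) gives
$$U_i=K_{ii}\phi_i+e_i,\qquad e_i=\sum_{l\ne i}\sigma_i\sigma_lK_{il}\phi_l+\sigma_i(G\tilde h)(z_i+\varrho\,\cdot). \tag{4.4}$$
Since $G$ is continuous off the diagonal, for $l\ne i$ we have
$$\|K_{il}\phi_l\|\le C\gamma^{-1}q_l,\qquad \sigma_i\sigma_lK_{il}\phi_l\ge c\gamma^{-1}q_l\ \text{ if }z_i,z_l\text{ are adjacent}. \tag{4.5}$$
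By (3.1), $U_i\le\phi_i+2T_i$ and $\phi_i\le|U_i|$. Combining these with (3.4) and (4.4) gives
$$(\kappa'-1)q_i+\langle e_i\rangle\le2T_i, \tag{4.6}$$
$$\|\phi_i\|\le C(q_i+\|e_i\|). \tag{4.7}$$
In particular,
$$q_i\le C\Big(T_i+\|\tilde h\|_\infty+\gamma^{-1}\sum_{l\ne i}q_l\Big). \tag{4.8}$$

(i) Put $S=T_{j-1}+\|\tilde h\|_\infty$. Sum (4.8) over $i<j$. For large $\gamma$ this gives
$$\sum_{i<j}q_i\le C(S+\gamma^{-1}q_j).$$
By (4.2), some $z_i$ with $i<j$ is adjacent to $z_j$. For this $i$, (4.5) and (4.6) give
$$2S\ge\langle e_i\rangle\ge c\gamma^{-1}q_j-C\gamma^{-1}\sum_{l<j}q_l-CS\ge(c\gamma^{-1}-C\gamma^{-2})q_j-CS .$$
So $q_j\le C\gamma S$ when $\gamma$ is large. It follows that $q_l\le C\gamma S$ and $\|e_l\|\le CS$ for all $l\le j$. By (4.7), $\|\phi_l\|\le C\gamma S$. Applying $G$ to (4.3) proves (i), with $C_1$ depending on $\varrho$.

(ii) Summing (4.8) over $i\le d$ gives $q_i\le C(1+\|h_0\|_\infty)$. Hence $\langle e_1\rangle=3+o(1)$ as $\varrho\to0$, uniformly over all solutions. This contradicts (4.6).

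(iii) As in (ii), $q_i\le C$. Hence $\|e_i\|\le C/\gamma$ and $\|\phi_i\|\le C$. By (3.3) and (4.4), $U_i-\kappa Kg(U_i)\to0$ as $\varrho\to0$, uniformly over all solutions. Since $K$ is compact, Lemma 5 shows that for small $\varrho$ each $U_i$ is close to $0$ or to $U_*$. So either $U_i<1$ on $\overline B_1$ or $U_i>3$ on $\overline B_1$.

Let $I$ be the set of indices of the second kind. Then $\phi_i=0$ for $i\notin I$, and
$$\phi_i-\sum_{l\in I}\sigma_i\sigma_lK_{il}\phi_l=-2\qquad(i\in I). \tag{4.9}$$
The operator on the left converges in norm to the invertible diagonal operator with entries $\mathrm{Id}-\kappa K$. So for each $I$ and small $\varrho$, the system (4.9) has exactly one solution, and its components tend to $U_*-2$. Thus there is at most one $u$ for each $I$.

Conversely, given the solution of (4.9), put
$$u_I=G\Big(\sum_{i\in I}\sigma_iW_i\,\phi_i\big((\cdot-z_i)/\varrho\big)\Big).$$
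For this function, $U_i=\phi_i+2\to U_*$ if $i\in I$, and $U_i\to0$ if $i\notin I$. So for small $\varrho$ it solves (4.3) and satisfies the stated inequalities.

Finally, let $L_Iu=0$. The functions $\sigma_iu(z_i+\varrho\,\cdot)$, $i\in I$, solve the homogeneous version of (4.9), so they vanish. Then $(L-\tau)u=0$, and so $u=0$. By the Fredholm alternative, $L_I$ is invertible. ∎

Fix $\varrho<r\ell_1$ so small that Lemma 7 holds, and that Lemma 6 holds with $B=B_{r\ell_1}$ and $a=\|\xi\|_\infty+1$. The function $W$ is now fixed.

## 5. The nonlinearity

Fix $\delta\in(0,1/30]$ with
$$4\|W\|_\infty\ell_1^2\delta^2\le\eta/3, \tag{5.1}$$
and put $\ell_n=\delta^{n-1}\ell_1$ for $n\ge1$. For $n\ge1$ define
$$E_n=\bigcup_{y\in P_n}\overline B(y,\ell_n/2),\qquad P_{n+1}'=\{z\in P_{n+1}:\operatorname{dist}(z,E_n)\le14\ell_{n+1}\}.$$
For every $n\ge1$ we then have
$$\bigcup_{y\in P_{n-1}}\overline B(y,\ell_{n-1}/2)\subset E_{n-1}\subset\bigcup_{z\in P_n'}\overline B(z,14\ell_n). \tag{5.2}$$
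Since $15\delta\le1/2$, we also have
$$\bigcup_{z\in P'_{n+1}}B(z,\ell_{n+1})\subset\bigcup_{y\in P_n}B(y,\ell_n). \tag{5.3}$$

A *well of generation $n$ centred at $z$* is the function
$$W_{z,n}(x)=\delta^{-2(n-1)}W\big(\delta^{-(n-1)}(x-z)\big).$$
It is supported in $B(z,r\ell_n)$. We arrange wells in *layers* $j=1,2,\dots$ as follows, where $n\geq1$.

| layer $j$ | centres | generation | sign $\sigma_j$ |
|---|---|---|---|
| $1\le j\le m$ | $z_j$ | $1$ | as in Section 4 |
| $m+2n-1$ | $Q_n$ | $n$ | $-1$ |
| $m+2n$ | $P'_{n+1}$ | $n+1$ | $+1$ |

Let $W_j$ be the sum of the wells in layer $j$. For $j\le m$ this agrees with the earlier notation.

For every $n\ge1$, the positive wells of generation $n$ are centred exactly at $P_n'$, and the negative ones exactly at $Q_n$. The points of $Q_1'$ carry two wells of generation $1$. So the sum of all wells of generation $n$ is at most $2\|W\|_\infty\delta^{-2(n-1)}$. By (5.1), for every $n\ge0$,
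$$\text{the sum of all wells of generation less than }n\text{ is at most }\tfrac13\eta\,\ell_n^{-2}. \tag{5.4}$$
For $n=0$ and $n=1$ this sum is empty.

For $1<p<1+2/N$ put
$$\Theta=\delta^{-1/(p-1)},\qquad T_j=\Theta^{(j-d)^+}.$$
For $0<\varepsilon\le1$ define
$$b_\varepsilon(t)=\varepsilon|t|^{p-1}t+\tau\big(g_\varepsilon(t)-g_\varepsilon(-t)\big),$$
$$f_\varepsilon(x,t)=b_\varepsilon(t)+\sum_{j\ge1}\sigma_jW_j(x)\,g_{T_j}(\sigma_jt). \tag{5.5}$$
The sum is locally finite in $t$, and every nonzero term has the sign of $t$. Also,
$$|b_\varepsilon(t)|\le(\varepsilon|t|^{p-1}+\tau)|t|,\qquad|b_\varepsilon(t)-\tau t|\le\varepsilon|t|^p+2\tau\varepsilon .$$

Given $p$, we always take $\varepsilon$ so small that
$$|b_\varepsilon(t)-\tau t|\le1\ \text{ for }|t|\le T_{m+1},\qquad \varepsilon\,T_{m+2n+1}^{\,p-1}\le\tfrac13\eta\,\ell_{n-1}^{-2}\ \text{ for all }n\ge1. \tag{5.6}$$
This is possible because $T_{m+2n+1}^{\,p-1}\ell_{n-1}^2=\delta^{-(m+2n+1-d)}\ell_{n-1}^2$ is bounded in $n$.

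**Growth of $f_\varepsilon$.** Write $f_\varepsilon=\varepsilon|t|^{p-1}t+k_\varepsilon$. The function $k_\varepsilon$ is smooth and vanishes for $|t|\le\varepsilon$. From the table,
$$\|W_j\|_\infty\le\|W\|_\infty\,\delta^{-(j-m)^+}\le\|W\|_\infty T_j^{p-1}.$$
Using (3.1) and summing a geometric series, we get for $t\ne0$
$$0\le\frac{k_\varepsilon}t\le\partial_tk_\varepsilon\le\tau\mathbf 1_{\{|t|>\varepsilon\}}+\sum_{j:\,T_j<|t|}\|W_j\|_\infty\le C_\varepsilon|t|^{p-1}. \tag{5.7}$$
Therefore
$$\partial_tf_\varepsilon-\frac{f_\varepsilon}t\ge\varepsilon(p-1)|t|^{p-1}\ge\frac{\varepsilon(p-1)}{\varepsilon+C_\varepsilon}\cdot\frac{f_\varepsilon}t . \tag{5.8}$$

## 6. The a priori estimate

**Proposition 8.** *There is a constant $C_*$, independent of $p$, $\varepsilon$, $j$ and $h$, with the following property. Assume (5.6), and let $j>d$. If*
$$Lu=f_\varepsilon(x,u)+h\qquad\text{and}\qquad\|u\|_\infty\le T_{j+1},$$
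*then $\|u\|_\infty\le C_*(T_{j-1}+\|h\|_\infty)$.*

*Proof.* Put $S=T_{j-1}+\|h\|_\infty\ge1$. Since $\|u\|_\infty\le T_{j+1}$, the layers after the $j$-th contribute nothing to the equation.

If $j\le m$, apply Lemma 7(i) with $\tilde h=h+b_\varepsilon(u)-\tau u$. By (5.6), $\|\tilde h\|_\infty\le S$, and so $\|u\|_\infty\le2C_1S$.

Now let $j>m$. Put $\sigma=-\sigma_j$ and $v=\sigma u$. There are two cases, each with $n\ge1$.

* **Case A:** $j=m+2n$. Then $\sigma=-1$, and we put $Z=Q_n$.
* **Case B:** $j=m+2n-1$. Then $\sigma=+1$, and we put $Z=P_n'$.

In both cases $Z$ is the set of centres of the wells of generation $n$ and sign $\sigma$. All these wells belong to layers before the $j$-th. Wells of sign $\sigma$ and of higher generation belong to layers after the $j$-th.

For $i\in\{n-1,n\}$, let $R_i$ be the sum of $-\xi u+b_\varepsilon(u)+h$ and the contributions to $f_\varepsilon(x,u)$ of all wells of generation less than $i$. By (4.1), (5.4) and (5.6),
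$$|R_i|\le\eta\,\ell_i^{-2}(|u|+S). \tag{6.1}$$

**Step 1. Each earlier well imposes a constraint.** Consider a well of generation $i$, centre $z$ and sign $\sigma'$ in a layer before the $j$-th. We claim that
$$\min_{\overline B(z,r\ell_i)}\sigma'u\le C_0S. \tag{6.2}$$
Suppose instead that $\tilde v=\sigma'u>C_0S$ on this ball. There, every term of $\sigma'f_\varepsilon(x,u)$ is nonnegative. The threshold $T$ of the well is at most $S$, so $g_T(\tilde v)\ge(1-2/C_0)\tilde v$. Also $|h|\le\tilde v$. Hence
$$-\Delta\tilde v+(\|\xi\|_\infty+1)\tilde v\ge(1-2/C_0)W_{z,i}\,\tilde v\quad\text{in }B(z,r\ell_i).$$
Since $\delta^{i-1}\le1$, the function $x\mapsto\tilde v(z+\delta^{i-1}x)$ on $B_{r\ell_1}$ contradicts Lemma 6. This proves (6.2).

**Step 2. A one-sided bound.** Put
$$D=\overline\Omega\setminus\bigcup_{z\in Z}B(z,\ell_n/2),\qquad M=\max_Dv .$$
We claim that
$$M\le2C_0S. \tag{6.3}$$
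Suppose that $M>2C_0S$.

Let $z\in Z$. Among the wells of generation at least $n$ in the first $j$ layers, only those of generation $n$ centred at $z$ meet $B(z,\ell_n)$. This holds because the balls of radius $\ell_n$ around $P_n\cup Q_n$ are disjoint; in Case A we also use (5.3). Thus
$$-\Delta v=\zeta+\sigma R_n\quad\text{in }B(z,\ell_n),$$
where $\zeta\ge0$ is supported in $B(z,r\ell_n)$. Moreover, $\partial B(z,\ell_n)\subset D$. By (6.1), (6.2) and Lemma 2,
$$v\le(1-\theta)M\quad\text{on }\partial B(z,\ell_n/2).$$

Hence the function
$$w=\big(v-(1-\theta)M\big)^+\ \text{ on }D,\qquad w=0\ \text{ on }\overline\Omega\setminus D,$$
is Lipschitz, and $\max w=\theta M$.

The set $\{w>0\}$ lies in $D$, and on it $0<v\le M$. On this set the wells of sign $-\sigma$ contribute nothing, because $v>0$. The wells of sign $\sigma$ and generation $n$ vanish on $D$. So
$$-\Delta v=\sigma R_n\le2\eta\,\ell_n^{-2}M\quad\text{a.e. on }\{w>0\}.$$

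Let $\phi\ge0$ be Lipschitz and vanish on $\{w=0\}$. Then
$$\int_\Omega\nabla w\cdot\nabla\phi=\int_\Omega\nabla v\cdot\nabla\phi=\int_\Omega(-\Delta v)\phi+\int_{\partial\Omega}\phi\,\partial_\nu v .$$
In the Dirichlet case, $\phi=0$ on $\partial\Omega$. In the Robin case, $\phi\,\partial_\nu v=-\beta v\phi\le0$. Therefore $w\in\mathcal S(2\eta\ell_n^{-2}M)$.

Since $2\eta\le c_1\theta$, Lemma 3 applies with $H=\theta M$. It gives
$$w\le(1-\vartheta)\theta M\quad\text{on }\overline\Omega\cap\bigcup_{z\in Z}\overline B(z,14\ell_n). \tag{6.4}$$
In Case A these balls cover $\overline\Omega$, which contradicts $\max w=\theta M$.

In Case B they cover $E_{n-1}$, by (5.2), and we repeat the argument at scale $\ell_{n-1}$. Put
$$w'=\big(w-(1-\vartheta)\theta M\big)^+ .$$
Then $\max w'=\vartheta\theta M$, and $w'=0$ on $E_{n-1}$. The positive wells of generation $n-1$, if there are any, are supported in $E_{n-1}$. Hence
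$$-\Delta v=R_{n-1}\le2\eta\,\ell_{n-1}^{-2}M\quad\text{a.e. on }\{w'>0\}.$$
As before, $w'\in\mathcal S(2\eta\ell_{n-1}^{-2}M)$.

We have $2\eta\le c_1\vartheta\theta$. So by (5.2), Lemma 3 applies at every point of $P_{n-1}$, with $\ell=\ell_{n-1}$ and $H=\vartheta\theta M$. It gives $w'\le(1-\vartheta)\vartheta\theta M$ on all of $\overline\Omega$, again a contradiction. This proves (6.3).

**Step 3. The two-sided bound.** Define
$$(Y,\ell)=\begin{cases}(P_n',\ \ell_n)&\text{in Case A},\\ (Q_{n-1},\ \ell_{n-1})&\text{in Case B with }n\ge2,\\ (Q_1',\ \ell_1)&\text{in Case B with }n=1.\end{cases}$$
We check the hypotheses of Lemma 4, with $2C_0S$ in place of $S$.

* Every ball $B(y,\ell)$, $y\in Y$, lies in $D$. This follows from the disjointness of the balls of a net, together with (5.3) in the second case. By (6.3), $v\le2C_0S$ on these balls.
* Every $y\in Y$ is the centre of a well of sign $-\sigma$, in a layer before the $j$-th, whose generation $i$ satisfies $\ell_i=\ell$. By (6.2), $\max_{\overline B(y,\ell/2)}v\ge-C_0S$.
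* Every point of $\overline\Omega$ is within distance $28\ell_{n-1}$ of $Y$. This is clear in the second case. In the other two cases, every point is within $14\ell_{n-1}$ of $E_{n-1}$, and every point of $E_{n-1}$ is within $14\ell_n$ of $Y$.
* Only wells of generation at most $n+1$ contribute to the equation. By (6.1),
$$|\Delta v|\le\big(\eta+4\|W\|_\infty\ell_1^2\big)\,\ell_{n+1}^{-2}(|v|+S).$$

The ratios $\ell_{n-1}/\ell_{n+1}$ are bounded in $n$. So Lemma 4 applies with a constant $A$ independent of $n$, $p$, $\varepsilon$ and $h$. It gives $\|u\|_\infty\le2C_0C_AS$. ∎

## 7. Proof of Theorem 1

The constant $C_*$ and the functions $h_0$ and $u_I$ do not depend on $p$, while $\Theta=\delta^{-1/(p-1)}\to\infty$ as $p\downarrow1$. Choose $p_0\in(1,1+2/N]$ so that for all $p\in(1,p_0)$,
$$\Theta\ge\max\Big\{2C_*,\ \ 2C_*\|h_0\|_\infty,\ \ 1+\max_I\|u_I\|_\infty\Big\}.$$
Fix such a $p$. We first prove (a)–(d) for $f_\varepsilon$ with $\varepsilon$ small.

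**The bound (d).** Let $Lu=f_\varepsilon(x,u)+h$. By (5.7) the equation is subcritical, so $u$ is bounded. Suppose that $\|u\|_\infty>\Theta=T_{d+1}$, and choose $j>d$ with $T_j<\|u\|_\infty\le T_{j+1}$. Since $T_{j-1}=T_j/\Theta$, Proposition 8 gives
$$\|u\|_\infty\le\tfrac12\|u\|_\infty+C_*\|h\|_\infty .$$
Thus every solution satisfies
$$\|u\|_\infty\le\max\{\Theta,\ 2C_*\|h\|_\infty\}. \tag{7.1}$$
This proves (d).

**Nonexistence (c).** Let $h=0$ or $h=h_0$. By (7.1), every solution satisfies $\|u\|_\infty\le\Theta$. Only the first $d$ layers contribute, and so
$$(L-\tau)u=\sum_{i=1}^d\sigma_iW_i\,g(\sigma_iu)+h+\big(b_\varepsilon(u)-\tau u\big).$$
The last term tends to $0$ uniformly as $\varepsilon\to0$. Since $G$ is compact, every sequence of solutions with $\varepsilon\to0$ has a uniformly convergent subsequence. Its limit solves (4.3) with $j=d$, all thresholds equal to $1$, and $\tilde h=h$.

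For $h=h_0$ this contradicts Lemma 7(ii). So (c) holds for small $\varepsilon$.

**The exact count.** Let $h=0$, and let $\mathcal B_I$ be the closed ball of radius $\alpha\le1$ around $u_I$ in $C(\overline\Omega)$. Take $\alpha$ so small that these balls are disjoint and the strict inequalities of Lemma 7(iii) hold throughout them. By the compactness argument above, for each such $\alpha$ and all small $\varepsilon$, every solution lies in some $\mathcal B_I$.

For $u\in\mathcal B_I$ we have $\|u\|_\infty\le\Theta$ and
$$f_\varepsilon(x,u)=b_\varepsilon(u)+\sum_{i\in I}W_i\,(u-2\sigma_i).$$
So on $\mathcal B_I$ the equation is equivalent to
$$u=\Phi_I(u):=u_I+L_I^{-1}\big(b_\varepsilon(u)-\tau u\big).$$
For small $\varepsilon$, $\Phi_I$ maps $\mathcal B_I$ into itself.

Suppose first that $I\ne\emptyset$. For $|t|\le\Theta$,
$$|b_\varepsilon'(t)-\tau|\le\varepsilon p\,\Theta^{p-1}+\tau\mathbf 1_{\{|t|\le3\varepsilon\}} .$$
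The operator $L_I^{-1}$ is bounded from $L^N(\Omega)$ to $C(\overline\Omega)$. So the Lipschitz constant of $\Phi_I$ on $\mathcal B_I$ is at most
$$C\Big(\varepsilon+\big|\{|u_I|\le\alpha+3\varepsilon\}\big|^{1/N}\Big),$$
with $C$ independent of $\alpha$ and $\varepsilon$. Since $u_I\not\equiv0$ and $|\Delta u_I|\le C|u_I|$, the zero set of $u_I$ has measure zero. Choosing first $\alpha$ and then $\varepsilon$ small makes $\Phi_I$ a contraction. So $\mathcal B_I$ contains exactly one solution, and this solution is nontrivial.

Now let $u\in\mathcal B_\emptyset$ be a solution. Then $Lu=Vu$, where $V=b_\varepsilon(u)/u$ on $\{u\ne0\}$ and $V=0$ elsewhere. For small $\varepsilon$,
$$0\le V\le\tau+\varepsilon\Theta^{p-1}<\lambda_+,\qquad V>0\ \text{ on }\{u\ne0\}.$$
Write $u=u'+u''$, where $u'$ is the spectral projection of $u$ onto the eigenvalues $\le0$ of $L$. Let $\mathcal Q$ be the quadratic form of $L$. Testing the equation with $u''-u'$ gives
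$$\mathcal Q(u'')-\int V(u'')^2=\mathcal Q(u')-\int V(u')^2 .$$
The left side is at least $(\lambda_+-\sup V)\|u''\|_2^2$, and the right side is at most $-\int V(u')^2$. Hence $u''=0$ and $\int Vu^2=0$, so $u=0$.

There are therefore exactly $2^d-1$ nontrivial solutions. This number is three if $\lambda_1>0$ and one if $\lambda_1\le0$.

**Signs.** Let $\lambda_1>0$, so that $\tau=0$ and $\varepsilon\Theta^{p-1}<\lambda_1$. The solution in $\mathcal B_{\{1\}}$ satisfies
$$(L-\varepsilon|u|^{p-1})u=W_1\,g(u)\ge0,$$
so it is positive by the maximum principle. In the same way, the solution in $\mathcal B_{\{2\}}$ is negative. The solution in $\mathcal B_{\{1,2\}}$ has $u(z_1)>3$ and $u(z_2)<-3$. This proves (a) and (b) for $f_\varepsilon$.

**Normalisation.** Fix $\varepsilon$ as above, put $s=\varepsilon^{1/(p-1)}$, and define
$$f(x,t)=s\,f_\varepsilon(x,t/s)=|t|^{p-1}t+s\,k_\varepsilon(x,t/s).$$
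The map $u\mapsto su$ is a bijection from the solutions of $Lu=f_\varepsilon(x,u)+h$ to those of $Lu=f(x,u)+sh$. So (a)–(d) hold for $f$. The inequalities (1.2) follow from (5.7) and (5.8), with $\mu=2+\varepsilon(p-1)/(\varepsilon+C_\varepsilon)$. ∎
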